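\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate,amsmath,amssymb,amsthm}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\sB}{{\mathcal{B}}}
\newcommand{\sG}{{\mathcal{G}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title[The Levi-flat Plateau problem for arbitrary surfaces]{The Levi-flat Plateau problem for arbitrary surfaces in a strictly convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $C^1$ surface in the boundary of a strictly convex domain $\Omega\subset\C^2$. We prove that $M$ bounds a possibly singular Levi-flat hypersurface: a compact set that is the interface between two pseudoconvex open sets and is laminated by holomorphic curves away from a closed nowhere dense subset. Nothing is assumed about the genus, the knot type, or the CR singularities of $M$, and $M$ need not be generic. The solution is selected by a Perron construction that controls the topology of its intersections with a family of parallel complex lines.
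\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

For a closed real surface $M\subset\C^2$, the \emph{Levi-flat Plateau problem} is the following question.

\medskip

\emph{Is $M$ the boundary of a real hypersurface foliated by holomorphic curves?}

\medskip

The corresponding problem in $\C^{n+1}$, $n\geq 2$, is overdetermined. Under the local necessary conditions and further global hypotheses, it was studied by Dolbeault--Tomassini--Zaitsev~\cite{DTZ}, Lebl--Noell--Ravisankar~\cite{LNR}, and Fang--Huang--Yin--Zhou~\cite{FHYZ}.

In $\C^2$ there is no such local condition, and the classical results concern surfaces in a strictly pseudoconvex boundary. Starting from the discs of Bishop~\cite{Bishop}, Bedford--Gaveau~\cite{BG}, Bedford--Klingenberg~\cite{BK}, and Kruzhilin~\cite{Kruzhilin} filled generic spheres by holomorphic discs. Shcherbina~\cite{Shcherbina} treated spheres that are continuous graphs. Forstneri\v{c}~\cite{Forstneric} filled tori fibered over a circle. Duval--Gayet~\cite{DG} studied generic unknotted totally real tori in $S^3$. They obtained a union of discs that resembles a Levi-flat hypersurface, leaving its regularity open. The results of \cite{LNR} in $\C^2$ also concern spheres.

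These arguments depend on the topology of $M$, because they fill $M$ by discs. In general the leaves can have any genus, and $M$ may bound almost no compact curves; see Examples~\ref{example:polynomial} and~\ref{example:eight}. For general boundaries there are weak solutions, which come from polynomial hulls \cite{Stout} or from the Levi equation \cite{ST}. They are described only by pseudoconvexity of the complement. By Wermer's example \cite{Wermer}, a set with pseudoconvex complement need not contain any holomorphic curve. In this paper we construct, for every surface in a strictly convex boundary, a weak solution that is laminated by holomorphic curves on a dense open subset.

We now fix the terminology. Throughout, $\Omega=\{\rho<0\}\subset\C^2$ is a bounded domain, where $\rho$ is smooth with positive definite real Hessian. We call such a domain \emph{strictly convex}. A \emph{closed surface} is a nonempty compact two-dimensional submanifold without boundary, not necessarily connected. If $M\subset\partial\Omega\cong S^3$ is a closed $C^1$ surface, then $\partial\Omega\setminus M$ is a disjoint union of two open sets $A$ and $B$, each with boundary $M$.

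A compact set $H$ is a \emph{weak solution} for $M$ if $H=\ol P\cap\ol Q$, where $P$ and $Q$ are disjoint relatively open subsets of $\ol\Omega$ such that
\begin{enumerate}[(W1)]
\item $P\cap\partial\Omega=B$ and $Q\cap\partial\Omega=A$;
\item $P\cup Q$ is dense in $\ol\Omega$;
\item $P\cap\Omega$ and $Q\cap\Omega$ are pseudoconvex.
\end{enumerate}
Then $H$ has no interior, $H\cap\partial\Omega=M$, and every path in $\ol\Omega$ from $A$ to $B$ meets $H$. Condition (W3) is imposed at all points, regular or not. It rules out, for example, piecewise linear spanning hypersurfaces with totally real creases.

A point $p\in H\cap\Omega$ is \emph{regular} if, in some complex affine coordinates, there is a homeomorphism
\begin{equation} \label{eq:chart}
F(z,\tau)=\bigl(z,f(z,\tau)\bigr)
\end{equation}
from a bidisc $\Delta\times T$ onto a neighborhood of $p$, with $f$ holomorphic in $z$, such that $F^{-1}(H)=\Delta\times E$ for some $E\subset T$. The remaining points of $H$, among which we count those of $M$, form the closed \emph{singular set}.

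\begin{thm} \label{thm:main}
Let $\Omega\subset\C^2$ be a strictly convex domain and let $M\subset\partial\Omega$ be a closed $C^1$ surface. Then $M$ has a weak solution $H$ whose singular set is nowhere dense in $H$.
\end{thm}

The solution need not be unique (Example~\ref{example:clifford}), and interior singular points do occur (Example~\ref{example:polynomial}). The theorem is a partial regularity result. We do not prove that the singular set has measure zero, nor that the transversal $E$ in \eqref{eq:chart} is an arc. Wherever $H$ is a $C^2$ hypersurface, it is Levi-flat in the classical sense.

Theorem~\ref{thm:main} follows from a more precise statement. Let $(z,w)$ be any complex affine coordinates and let $\pi(z,w)=z$. For $X\subset\C^2$, write $X_z=\{w:(z,w)\in X\}$ for the \emph{slice} of $X$ over $z$.

\begin{thm} \label{thm:slices}
Let $\Omega$ and $M$ be as in Theorem~\ref{thm:main}. There are a weak solution $H=\ol P\cap\ol Q$ and a relatively closed nowhere dense set $\Sigma\subset\pi(\Omega)$ such that:
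\begin{enumerate}[(a)]
\item For every $z$, the components of $P_z\cap\Omega_z$ are simply connected, and every component of $P_z$ meets $B_z$.
\item Every point of $H\cap\Omega$ outside $\pi^{-1}(\Sigma)$ is regular, with a chart \eqref{eq:chart} in the given coordinates.
\item No regular value of $\pi|_M$ with at most two preimages lies in $\Sigma$.
\end{enumerate}
\end{thm}

If the polynomial hull $\widehat M$ is thin, all projections give the same solution.

\begin{cor} \label{cor:thin}
Let $\Omega$ and $M$ be as in Theorem~\ref{thm:main}. Every weak solution is contained in $\widehat M$. If $\widehat M$ has no interior, then the weak solution $H$ is unique, and the singular points of $H$ in $\Omega$ have nowhere dense image under every nonconstant complex linear function.
\end{cor}

The main new point is the choice of $P$. The obvious candidates are the largest and the smallest weak solutions, but we have no control over the closed curves in their slices. Instead we take the smallest pseudoconvex neighborhood of $B$ whose slices have no holes. Its slices then have no islands either, so the topology of a general slice is bounded in terms of the finite set $M_z$. Over small discs on which this topology is constant, the problem reduces to filling spheres, whatever the genus of $M$.

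Two ideas in the proof come from earlier work. Duval--Gayet~\cite{DG} approximate a nonspherical boundary by spheres and pass to the limit in the fillings. Forstneri\v{c}~\cite{Forstneric} and S\l{}odkowski~\cite{Sl89} showed that connected and simply connected slices lead to holomorphic graphs.

The paper is arranged as follows. In \S\ref{section:prelim} we state the known results that we use and derive some properties of filled spheres. Examples are given in \S\ref{section:examples}. The weak solution is constructed in \S\ref{section:construction}, and its regularity is proved in \S\ref{section:regularity}. Theorem~\ref{thm:main} and Corollary~\ref{cor:thin} are deduced in \S\ref{section:conclusion}.

\section{Preliminaries} \label{section:prelim}

We write $\Delta(a,r)$ for the open disc with center $a$ and radius $r$, and $L_z=\pi^{-1}(z)$ for a \emph{vertical line}. Pseudoconvex open sets may be disconnected.

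Let $G\subset\C^2$ be pseudoconvex. A relatively closed set $X\subset G$ is \emph{pseudoconcave} if $G\setminus X$ is pseudoconvex. We use the following characterization, which is special to dimension two.

\begin{thm}[S\l{}odkowski \cite{Sl86}] \label{thm:test}
A relatively closed set $X\subset G$ is pseudoconcave if and only if there is no smooth strictly plurisubharmonic function, defined near a point $p\in X$, whose restriction to $X$ has a local maximum at $p$.
\end{thm}

In particular, $X$ is pseudoconcave if each of its points lies on a nonconstant holomorphic disc in $X$, or in a smaller pseudoconcave set.

\begin{lemma} \label{lemma:concave}
Let $G$ be bounded and pseudoconvex.
\begin{enumerate}[(a)]
\item Suppose $X\subset\ol G$ is compact and $X\cap G$ is pseudoconcave. If $\psi$ is smooth and plurisubharmonic near $\ol G$, then $\max_X\psi$ is attained on $X\cap\partial G$. Hence $X$ lies in the polynomial hull of $X\cap\partial G$.
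\item Suppose $G_j\subset G$ are pseudoconvex, each compact subset of $G$ lies in $G_j$ for all large $j$, and $X_j$ is pseudoconcave in $G_j$. Then the set $X$ of all limits in $G$ of sequences $p_\nu\in X_{j_\nu}$ with $j_\nu\to\infty$ is pseudoconcave.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Theorem~\ref{thm:test} to $\psi+\epsilon(|z|^2+|w|^2)$ and let $\epsilon\to0$.

For (b), suppose $\psi$ is strictly plurisubharmonic and $\psi|_X$ has a local maximum at $p$. Subtract a small multiple of the squared distance to $p$. Then $\psi<\psi(p)$ on $X\cap\partial\beta$ for a small closed ball $\beta$ centered at $p$. For infinitely many $j$, the maximum of $\psi$ on $X_j\cap\beta$ is therefore attained in the interior of $\beta$. This contradicts Theorem~\ref{thm:test}.
\end{proof}

We also need a standard fact of plane topology.
\begin{enumerate}
\item[($*$)] Let $W$ be a bounded convex plane domain and let $X\subset\ol W$ be compact. If a component of $X$ does not meet $\partial W$, then it is enclosed by a Jordan curve in $W\setminus X$.
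\end{enumerate}

Our only source of holomorphic curves is the filling theorem for spheres. The form below is summarized in \cite[\S1]{DG}.

\begin{thm}[Bedford--Klingenberg \cite{BK}; see also \cite{Kruzhilin}] \label{thm:BK}
Let $G\subset\C^2$ be a bounded strictly pseudoconvex domain with smooth boundary. Every smooth $2$-sphere in $\partial G$ has arbitrarily $C^2$-small perturbations $S\subset\partial G$ with the following properties.
\begin{enumerate}[(a)]
\item $S$ bounds a compact $3$-ball $\sB\subset\ol G$ with $\sB\cap\partial G=S$.
\item $\sB\cap G$ is foliated by holomorphic discs, continuous up to the boundary, with boundaries in $S$. All but finitely many of them are smoothly embedded closed discs.
\item $\sB$ lies in every pseudoconvex open set that contains $S$.
\end{enumerate}
\end{thm}

We call such a sphere \emph{fillable}, $\sB$ its \emph{filling}, and the smoothly embedded discs its \emph{smooth leaves}. The union of the smooth leaves is dense in $\sB$.

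Suppose $G$ is strictly convex, and let $D\subset\partial G$ be one of the two closed $3$-balls bounded by $S$. By Alexander duality, $\ol G\setminus\sB$ has two components, and each contains one component of $\partial G\setminus S$. The \emph{cap over $D$} is the union $Z$ of $\sB$ and the component that contains $D\setminus S$. It is compact, and $Z\cap\partial G=D$.

\begin{lemma} \label{lemma:cap}
Let $G$, $S$, $\sB$, and $Z$ be as above.
\begin{enumerate}[(a)]
\item $Z\cap G$ is pseudoconcave.
\item For every $z$, each component of $Z\cap L_z$ meets $\partial G$.
\item Suppose that, for each $z$ in a disc $\Delta_1$, the line $L_z$ meets $S$ transversally in exactly two points. Then $\pi$ is injective on $\Lambda\cap\pi^{-1}(\Delta_1)$ for each open smooth leaf $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $Z\cap G$ is interior to $Z$ or lies on a leaf. This gives (a).

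Suppose a component of $Z\cap L_z$ misses $\partial G$. By ($*$), it lies in a Jordan domain $W\Subset G\cap L_z$ with $\partial W\cap Z=\emptyset$. Let $\Lambda$ be a leaf. Its boundary bounds a $2$-chain $\Theta$ in $S$, and the cycle $\Lambda-\Theta$ bounds in $\sB$. Since $\partial W$ misses $\sB$, the intersection number of this cycle with $W$ is zero. As $W$ misses $\Theta$, we get $W\cdot\Lambda=0$.

The leaf $\Lambda$ cannot both lie in $L_z$ and meet $W$, because it would then cross $\partial W$. Positivity of intersections therefore gives $W\cap\Lambda=\emptyset$. So $\ol W$ is a connected set that misses $\sB$ and has its boundary outside $Z$. It follows that $W\cap Z=\emptyset$, a contradiction. This proves (b).

For (c), the Jordan curve $\partial\Lambda$ bounds a disc $\Theta\subset S$. Let $z\in\Delta_1\setminus\pi(\partial\Lambda)$. The two points of $L_z\cap S$ have opposite signs, because $L_z\cdot S=0$. Hence
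\[
L_z\cdot\Lambda=L_z\cdot\Theta\leq 1 .
\]
The leaf $\Lambda$ is not contained in a line $L_z$ with $z\in\Delta_1$, since such a line meets $S$ in only two points. So $\pi$ is open on $\Lambda\cap\pi^{-1}(\Delta_1)$. If a value had two preimages, so would all nearby values. This is impossible, because the smooth curve $\pi(\partial\Lambda)$ has no interior.
\end{proof}

Finally, we recall two results in one variable. The first follows from Beurling's projection theorem \cite[Chapter~III]{GM}.

\begin{prop} \label{prop:beurling}
There is an absolute constant $c\in(0,\frac14)$ with the following property. Suppose $U\subset\Delta(z_0,r/2)$ is a simply connected domain that does not contain $\Delta(z_0,cr)$. Then at each point of $U\cap\Delta(z_0,cr)$, the harmonic measure of $\partial U\cap\Delta(z_0,r/2)$ in $U$ is at least $\frac12$.
\end{prop}

The second is the extension theorem for holomorphic motions \cite{Sl91}, combined with the $\lambda$-lemma \cite{MSS}.

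\begin{thm} \label{thm:motion}
Let $\sG$ be a family of pairwise disjoint graphs of holomorphic functions on a disc $\Delta$ centered at $z_0$. There is a homeomorphism $F(z,\tau)=(z,f(z,\tau))$ of $\Delta\times\C$, holomorphic in $z$ and with $f(z_0,\tau)=\tau$, such that each member of $\sG$ equals $F(\Delta\times\{\tau\})$ for some $\tau$.
\end{thm}

\section{Examples} \label{section:examples}

In these examples $\Omega$ is the unit ball.

\begin{example} \label{example:clifford}
Let $a,b>0$ with $a^2+b^2=1$. Let $M=\{|z|=a,\ |w|=b\}$ and $B=\partial\Omega\cap\{|z|<a\}$. Both solid tori
\[
H_1=\ol\Omega\cap\{|z|=a\} \qquad\text{and}\qquad H_2=\ol\Omega\cap\{|w|=b\}
\]
are weak solutions, so uniqueness fails. For $H_2$ we have $P=\{|w|>b\}$, and its slices are annuli. The solution in Theorem~\ref{thm:slices} is $H_1$. It lies entirely over the critical values of $\pi|_M$, so vertical leaves must be allowed in Theorem~\ref{thm:main}. Interchanging $z$ and $w$ produces $H_2$.
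\end{example}

\begin{example} \label{example:polynomial}
Let $q$ be a polynomial such that $0$ is a regular value of $\Im q$ on $\partial\Omega$, and suppose $M=\partial\Omega\cap\{\Im q=0\}$ is nonempty. Then $\widehat M\subset\{\Im q=0\}$. By Corollary~\ref{cor:thin}, the only weak solution is $H=\ol\Omega\cap\{\Im q=0\}$. Its leaves are the curves $\{q=t\}$ with $t$ real, and they can have any genus.

If $q=w^2-z^2$, then $M$ is a torus and $H$ is the cone over $M$. The origin is singular. Indeed, the leaf through a regular point is a limit of curves disjoint from $H$. By Hurwitz's theorem it is the only curve in $H$ through that point. But $H$ contains both lines $w=\pm z$.

If $q=w^2-z$, then $H$ is smooth. Its slices $\{\Im w^2=\Im z\}$ reconnect as $z$ crosses the real axis near $0$. Such values of $z$ belong to $\Sigma$, so $H\cap\pi^{-1}(\Sigma)$ can be larger than the singular set.
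\end{example}

\begin{example} \label{example:eight}
Consider the map $(z,w)\mapsto(2zw,|z|^2-|w|^2)$ from $S^3$ to $S^2$. Let $M$ be the preimage of a simple closed curve whose projection to $\C$ is a figure eight avoiding the origin. This torus bounds only one compact Riemann surface, an annulus; see \cite{DG}, which builds on \cite{Alexander}. Theorem~\ref{thm:main} still applies to $M$. So the leaves it produces need not continue to compact curves with boundary in $M$.
\end{example}

\section{Construction of the solution} \label{section:construction}

Fix $\Omega$, $M$, $A$, $B$, and the coordinates $(z,w)$. Call a relatively open set $U\subset\ol\Omega$ \emph{admissible} if
\begin{enumerate}[(i)]
\item $U\cap\partial\Omega=B$;
\item $U\cap\Omega$ is pseudoconvex;
\item for every $z$ and every Jordan curve in $U_z\cap\Omega_z$, the domain enclosed by the curve lies in $U_z$.
\end{enumerate}

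\begin{lemma} \label{lemma:smallest}
There is a smallest admissible set $P$. It satisfies $\ol P\cap\partial\Omega=\ol B$.
\end{lemma}

\begin{proof}
Choose $g\in C^\infty(\C^2)$ with $g<0$ on $B$ and $g>0$ on $A$. Choose $C$ so large that $C\rho\pm g$ are plurisubharmonic near $\ol\Omega$. The set
\[
U^+=\ol\Omega\cap\{g+C\rho<0\}
\]
is admissible, where (iii) follows from the maximum principle. Its closure misses $A$.

Let $U$ be any admissible set. The compact set $\ol\Omega\setminus U$ is pseudoconcave in $\Omega$ and meets $\partial\Omega$ in $\ol A$. By Lemma~\ref{lemma:concave}(a), $C\rho-g\leq0$ on it. Thus $U$ contains the fixed relative neighborhood $\ol\Omega\cap\{g-C\rho<0\}$ of $B$.

Let $P$ be the relative interior of the intersection of all admissible sets. By the preceding paragraphs, $P$ satisfies (i) and $\ol P\cap\partial\Omega=\ol B$. The interior of an intersection of pseudoconvex open sets is pseudoconvex, which gives (ii).

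For (iii), let $\gamma\subset P_z\cap\Omega_z$ be a Jordan curve. Then $\gamma\subset P_{z'}\cap\Omega_{z'}$ for all $z'$ in a neighborhood of $z$. The domain enclosed by $\gamma$ therefore lies in $U_{z'}$ for all these $z'$ and all admissible $U$. So it lies in $P_z$.
\end{proof}

From now on $P$ denotes this set, and $Q=\ol\Omega\setminus\ol P$.

\begin{lemma} \label{lemma:weak}
The set $H=\ol P\cap\ol Q$ is a weak solution.
\end{lemma}

\begin{proof}
It remains only to show that $Q\cap\Omega$ is pseudoconvex. Suppose it is not. By Theorem~\ref{thm:test}, a strictly plurisubharmonic function $\psi$ has a local maximum on $\ol P$ at some $p\in\ol P\cap\Omega$. Subtract a small multiple of the squared distance to $p$, and add a constant. We obtain a closed ball $\beta\subset\Omega$ centered at $p$ such that $\psi(p)>0$ and $\psi<0$ on $\ol P\cap\partial\beta$.

Define $\chi=\max(\psi,0)$ on $P\cap\beta$ and $\chi=0$ on $P\setminus\beta$. This function is continuous on $P$ and plurisubharmonic on $P\cap\Omega$. The set $\{x\in P:\chi(x)<\psi(p)/2\}$ is admissible, where (iii) again follows from the maximum principle. It omits the points of $P$ near $p$, which contradicts minimality.
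\end{proof}

Condition (iii) excludes holes in the slices of $P$. Minimality also excludes islands.

\begin{lemma} \label{lemma:islands}
For every $z$, each component of $P_z$ meets $B_z$.
\end{lemma}

\begin{proof}
Let $P^0$ be the set of $(z,w)\in P$ such that $w$ is joined to $B_z$ by a path in $P_z$. The set $P$ is relatively open, and the nonempty convex slices of $\ol\Omega$ vary continuously. So such a path can be moved to nearby slices, and $P^0$ is relatively open. Conditions (i) and (iii) for $P^0$ are immediate.

A point of $\Omega\setminus P^0$ either belongs to the pseudoconcave set $\Omega\setminus P$, or lies on a vertical disc contained in $P\setminus P^0$. By Theorem~\ref{thm:test}, $\Omega\setminus P^0$ is pseudoconcave. Hence $P^0$ is admissible, and $P^0=P$.
\end{proof}

This proves part (a) of Theorem~\ref{thm:slices}. We next define $\Sigma$.

The regular values of $\pi|_M$ form an open subset of $\pi(\Omega)$. It is dense by Sard's theorem, which holds for $C^1$ maps between surfaces. Over a small disc of regular values, $M$ is a union of disjoint $C^1$ graphs
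\[
w=m_1(z),\ \ldots,\ w=m_{2k}(z), \qquad k\geq0 .
\]
Their points divide the circle $\partial\Omega_z$ into arcs that lie alternately in $A_z$ and $B_z$. If $k\geq1$, denote the arcs in $B_z$ by $b_1(z),\ldots,b_k(z)$, numbered continuously in $z$.

Write $i\sim_z i'$ if $b_i(z)$ and $b_{i'}(z)$ lie in the same component of $P_z$. We call this equivalence relation the \emph{pattern} at $z$. Let $\Sigma$ be the complement in $\pi(\Omega)$ of the set of regular values near which the pattern is constant.

For each pair $i,i'$, the set $\{z:i\sim_z i'\}$ is open, so its boundary is nowhere dense. There are finitely many pairs. Hence $\Sigma$ is relatively closed and nowhere dense. If $k\leq1$, only one pattern is possible. This proves part (c) of Theorem~\ref{thm:slices}.

If $k=0$, then $\partial\Omega_z$ lies in $A_z$ or in $B_z$. In the first case $P_z$ is empty, by Lemma~\ref{lemma:islands}. In the second case $P_z=\ol{\Omega_z}$, by (iii). So $H$ has no points over a disc of regular values with $k=0$.

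\section{Regularity away from changes of pattern} \label{section:regularity}

In this section we prove part (b) of Theorem~\ref{thm:slices}. Boundaries of $P$ and of its subsets are taken relative to $\ol\Omega$.

Fix $z_0\in\pi(\Omega)\setminus\Sigma$ with $k\geq1$, and fix $\epsilon>0$. Choose $\Delta=\Delta(z_0,r)$ so small that $\ol\Delta$ lies in a disc of regular values with constant pattern, and
\begin{equation} \label{eq:osc}
|m_i(z)-m_i(z_0)|<\epsilon \qquad\text{for all } z\in\ol\Delta \text{ and all } i .
\end{equation}
Put
\[
\Delta_1=\Delta(z_0,r/2), \qquad \Omega'=\Omega\cap\pi^{-1}(\Delta).
\]

Let $I$ be an equivalence class of the pattern. Let $P^I\subset\ol{\Omega'}$ be the set whose slice over $z\in\ol\Delta$ is the component of $P_z$ containing the arcs $b_i(z)$, $i\in I$. The sets $P^I$ are relatively open in $\ol{\Omega'}$ and pairwise disjoint. By Lemma~\ref{lemma:islands}, their union is $P\cap\ol{\Omega'}$. In particular, each is relatively closed in $P$.

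Fix $I$, and set $K=\partial\Omega'\setminus P^I$. The first step is to surround $K$ by spheres.

\begin{lemma} \label{lemma:spheres}
There are strictly convex domains $G_j\Subset\Omega'$, with each compact subset of $\Omega'$ contained in $G_j$ for all large $j$, and fillable spheres $S_{j,e}\subset\partial G_j$, $1\leq e\leq|I|$, bounding closed balls $D_{j,e}\subset\partial G_j$, such that:
\begin{enumerate}[(a)]
\item $S_{j,e}\subset P^I$.
\item $\partial G_j\setminus P^I\subset\bigcup_e D_{j,e}$.
\item $\sup\{\dist(p,K):p\in D_{j,e}\}\to0$ as $j\to\infty$.
\item For $z\in\Delta_1$, the line $L_z$ meets $S_{j,e}$ transversally in exactly two points. The $w$-coordinate of each is within $3\epsilon$ of one of the numbers $m_i(z_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_j=\{p\in\partial\Omega':\dist(p,K)\geq1/j\}$, a compact subset of $P^I$. We consider only large $j$. Then for $z\in\ol\Delta$ and $i\in I$, the slice $(C_j)_z$ meets $b_i(z)$, and the two components of $b_i(z)\setminus(C_j)_z$ adjacent to the ends of $b_i(z)$ have length less than $\epsilon$. Call these components \emph{end arcs}.

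For $z\in\partial\Delta$, a \emph{polygon} is a closed topological disc in $P^I_z$ of the following kind. It meets $\partial\Omega_z$ in one closed subarc of each $b_i(z)$, $i\in I$. The rest of its boundary consists of $|I|$ disjoint smooth arcs transverse to $\partial\Omega_z$, which we call its \emph{free sides}.

Every compact subset of $P^I_z$ lies in the interior, relative to $\ol{\Omega_z}$, of a polygon. To see this, enlarge the set to a connected compact subsurface of $P^I_z$ that meets each $b_i(z)$, $i\in I$, in one arc and has smooth relative boundary transverse to $\partial\Omega_z$. Then add the complementary components that miss $\partial\Omega_z$. They lie in $P^I_z$ by (iii).

Call a polygon \emph{large} if its relative interior contains $(C_j)_z$. Any two large polygons lie in the relative interior of a third. The region between two nested polygons is a disjoint union of rectangles. Hence any two large polygons are joined by a smooth isotopy of large polygons.

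Trivialize the disc bundle $\ol{\Omega'}\to\ol\Delta$ smoothly. Since $P^I$ is open and $C_j$ is closed, a compact family of large polygons at $z$ remains such a family at nearby points of $\partial\Delta$. So we can divide $\partial\Delta$ into finitely many arcs and use one large polygon on each. Near each division point we insert an isotopy. The result is a smooth closed family of large polygons $N_z$, $z\in\partial\Delta$.

The corners of $N_z$ lie in the end arcs. The end arcs are intervals, and together they form an open subset of $\partial\Omega\cap\pi^{-1}(\ol\Delta)$. A partition of unity therefore extends each corner to a smooth section over $\ol\Delta$ with values in the corresponding end arcs. For $i\in I$, two of these sections bound a closed subarc of $b_i(z)$.

Let $N\subset\partial\Omega'$ be the union of these subarcs, for $z\in\ol\Delta$, and of the polygons $N_z$, for $z\in\partial\Delta$. Then $N$ is a compact subset of $P^I$, and its relative interior contains $C_j$. The boundary of $N$ in $\partial\Omega'$ consists of $|I|$ disjoint piecewise smooth spheres. Each is made of the annulus swept out by one free side and the graphs of two sections. The closure of $\partial\Omega'\setminus N$ is the union of $|I|$ balls bounded by these spheres, and these balls lie within distance $1/j$ of $K$.

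Now consider
\[
G=\bigl\{e^{\nu\rho}+e^{\nu(|z-z_0|^2-r^2)}<1\bigr\}.
\]
For large $\nu$ this is a strictly convex domain, relatively compact in $\Omega'$, and it increases to $\Omega'$ as $\nu\to\infty$. Radial projection from a fixed point of $\Omega'$ gives homeomorphisms $\partial\Omega'\to\partial G$. They tend to the identity uniformly, and in $C^1$ over $\Delta(z_0,3r/4)$.

Take $\nu\geq j$ so large that $N$ is moved into $P^I$, and put $G_j=G$. Project the spheres and balls to $\partial G_j$, round the corners, and perturb the spheres by Theorem~\ref{thm:BK}. If $\nu$ is large enough and the last two changes are small enough, then (a), (b), and (c) hold. Over $\Delta_1$, each new sphere is $C^1$-close to the graphs of two sections. Together with \eqref{eq:osc}, this gives (d).
\end{proof}

Let $\sB_{j,e}$ be the filling of $S_{j,e}$, and let $Z_{j,e}$ be the cap over $D_{j,e}$. Since $S_{j,e}$ lies in the pseudoconvex open set $P\cap\Omega$, so does $\sB_{j,e}$. The filling is connected and lies over $\Delta$, so
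\begin{equation} \label{eq:inside}
\sB_{j,e}\subset P^I .
\end{equation}
Let $Z\subset\ol{\Omega'}$ be the compact set of all limits of sequences $p_\nu\in Z_{j_\nu,e_\nu}$ with $j_\nu\to\infty$. The next lemma is where the minimality of $P$ is compared with the fillings.

\begin{lemma} \label{lemma:disjoint}
$Z\cap P^I=\emptyset$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lemma:cap}(a) and~\ref{lemma:concave}(a), $Z_{j,e}$ lies in the polynomial hull of $D_{j,e}$. By Lemma~\ref{lemma:spheres}(c), it follows that $Z\subset\widehat K$.

We first show that $\widehat K$ contains no point $p\in P^I\cap\partial\Omega'$. If $p\in\partial\Omega$, strict convexity gives an entire function that peaks at $p$ on $\ol\Omega$. Since $p\notin K$, we get $p\notin\widehat K$.

Otherwise $p=(\zeta,\omega)$ with $\zeta\in\partial\Delta$. The complement of $K_\zeta=\ol{\Omega_\zeta}\setminus P^I_\zeta$ in $\C$ is connected, because $P^I_\zeta$ is connected and meets $\partial\Omega_\zeta$. By Runge's theorem, there is a polynomial $q(w)$ with $q(\omega)=1$ and $|q|<\frac12$ on $K_\zeta$. Let $\ell(z)$ be an affine function with $\ell(\zeta)=1$ and $|\ell|<1$ on $\ol\Delta\setminus\{\zeta\}$. For large $n$, the polynomial $\ell(z)^nq(w)$ equals $1$ at $p$ and has modulus less than $1$ on $K$. Again $p\notin\widehat K$.

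Thus $Z\cap P^I\subset\Omega'$. We claim that
\[
P'=P\setminus(Z\cap P^I)
\]
is admissible. The removed set is relatively closed in $P$ and misses $\partial\Omega$. So $P'$ is relatively open and satisfies (i).

By Lemma~\ref{lemma:concave}(b), $Z\cap\Omega'$ is pseudoconcave in $\Omega'$. A point of $\Omega\setminus P'$ either lies in the pseudoconcave set $\Omega\setminus P$, or has a neighborhood in $\Omega'$ in which $\Omega\setminus P'$ coincides with $Z$. Theorem~\ref{thm:test} now gives (ii).

To check (iii), let $(z,w)\in Z$ with $z\in\Delta$. Choose points of the caps $Z_{j,e}$ that converge to $(z,w)$. By Lemma~\ref{lemma:cap}(b), each is joined to $\partial G_j$ by a continuum lying in the cap and in a vertical line. A Hausdorff limit of these continua is a continuum in $Z_z$ that joins $w$ to $\partial\Omega_z$.

Now let $\gamma\subset P'_z\cap\Omega_z$ be a Jordan curve. The domain it encloses lies in $P_z$. Suppose this domain contains a point of $Z_z\cap P^I_z$. Then $\gamma\subset P^I_z$, and the continuum just constructed meets $\gamma$. This is impossible, since $\gamma\subset P'_z$. Hence (iii) holds.

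So $P'$ is admissible, and minimality gives $P'=P$.
\end{proof}

\begin{lemma} \label{lemma:limit}
Let $x\in\partial P^I\cap\Omega'$. Every open ball $\beta\Subset\Omega'$ centered at $x$ meets $\bigcup_e\sB_{j,e}$ for all large $j$.
\end{lemma}

\begin{proof}
Take $j$ so large that $\beta\subset G_j$, and put $z=\pi(x)$. Let $Y$ be the component of $(\ol{G_j}\cap L_z)\setminus P^I$ that contains $x$.

The set $Y$ meets $\partial G_j$. Otherwise ($*$) gives a Jordan curve in $P^I\cap L_z$ that encloses $x$, and (iii) forces $x\in P^I$. By Lemma~\ref{lemma:spheres}(b), $Y$ meets some $D_{j,e}$. By \eqref{eq:inside}, $Y$ misses $\sB_{j,e}$. As $Y$ is connected, $Y\subset Z_{j,e}$, and so $x\in Z_{j,e}$.

If $\beta$ misses $\sB_{j,e}$, it follows that $\beta\subset Z_{j,e}$. If this happened for infinitely many $j$, we would have $\beta\subset Z$. But $\beta$ meets $P^I$, which contradicts Lemma~\ref{lemma:disjoint}.
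\end{proof}

It remains to show that the leaves of the fillings do not shrink in the limit. Let $R\geq1$ bound the diameter of $\Omega$, and put
\[
q(w)=\prod_{i=1}^{2k}\bigl(w-m_i(z_0)\bigr), \qquad \Delta_2=\Delta(z_0,cr),
\]
where $c$ is the constant in Proposition~\ref{prop:beurling}.

\begin{lemma} \label{lemma:graph}
Assume $3\epsilon<1$. Let $(z_1,w_1)$ lie on an open smooth leaf $\Lambda$ of $\sB_{j,e}$. If $z_1\in\Delta_2$ and $|q(w_1)|>R^{2k}\sqrt{3\epsilon}$, then $\Lambda$ contains a holomorphic graph over all of $\Delta_2$ that passes through $(z_1,w_1)$.
\end{lemma}

\begin{proof}
Let $\Lambda_1$ be the component of $\Lambda\cap\pi^{-1}(\Delta_1)$ that contains $(z_1,w_1)$. Since $\Lambda$ is a disc, the maximum principle shows that $\Lambda_1$ is simply connected. By Lemmas~\ref{lemma:cap}(c) and~\ref{lemma:spheres}(d), $\Lambda_1$ is the graph of a holomorphic function $h$ on a simply connected domain $U\subset\Delta_1$.

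We have $|q\circ h|\leq R^{2k}$ on $U$. Over a point of $\partial U\cap\Delta_1$, all cluster points of the graph lie in $\partial\Lambda\subset S_{j,e}$. By Lemma~\ref{lemma:spheres}(d),
\[
\limsup|q\circ h|\leq3\epsilon R^{2k}
\]
at such a point. If $U$ did not contain $\Delta_2$, Proposition~\ref{prop:beurling} and the two-constants theorem would give $|q(w_1)|\leq R^{2k}\sqrt{3\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slices}]
Only part (b) remains. Let $x=(z_0,w_0)\in H\cap\Omega$ with $z_0\notin\Sigma$. Then $k\geq1$. Also $q(w_0)\neq0$, because the points $m_i(z_0)$ lie on $\partial\Omega_{z_0}$.

Choose $\eta>0$ such that $\ol{\Delta(w_0,\eta)}\subset\Omega_{z_0}$ and $|q|>\frac12|q(w_0)|$ on $\Delta(w_0,\eta)$. Next choose $\epsilon<\frac13$ with $R^{2k}\sqrt{3\epsilon}<\frac12|q(w_0)|$. Finally choose $r$ as at the start of this section, and so small that
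\[
V=\Delta_2\times\Delta(w_0,\eta)\subset\Omega' .
\]

Let $\sG$ be the family of holomorphic graphs over $\Delta_2$ that lie in $\partial P$ and are locally uniform limits of holomorphic graphs contained in $P$.

Distinct members of $\sG$ are disjoint. Indeed, let $h$ and $\tilde h$ define two members, and let $h_\nu\to h$ with graphs in $P$. The functions $h_\nu-\tilde h$ have no zeros. By Hurwitz's theorem, $h-\tilde h$ vanishes either identically or nowhere.

The members of $\sG$ cover $\partial P\cap V$. To see this, let $y\in\partial P\cap V$. Then $y\in\partial P^I$ for some class $I$. By Lemma~\ref{lemma:limit}, $y$ is a limit of points on smooth leaves of the corresponding fillings $\sB_{j,e}$, with $j\to\infty$. By Lemma~\ref{lemma:graph}, these points lie on holomorphic graphs over $\Delta_2$ contained in the fillings.

By Montel's theorem, a subsequence of these graphs converges to a graph through $y$. By \eqref{eq:inside}, the limit lies in $\ol{P^I}$. It also lies in $Z$, so it misses $P^I$ by Lemma~\ref{lemma:disjoint}. It therefore lies in $\partial P^I$, and since it lies over $\Delta$, in $\partial P$. Thus it belongs to $\sG$.

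Apply Theorem~\ref{thm:motion} to $\sG$. Restrict the resulting homeomorphism $F$ to a bidisc $\Delta_3\times T$ centered at $(z_0,w_0)$ whose image lies in $V$. If a disc $F(\Delta_3\times\{\tau\})$ meets $\partial P$, then it is part of a member of $\sG$, so it lies in $\partial P$. Otherwise it is a connected subset of $P\cup Q$, so it lies in $P$ or in $Q$.

Hence $F^{-1}(P)$ and $F^{-1}(Q)$ are products with $\Delta_3$. The same is then true of their closures, and of $F^{-1}(H)$. So $x$ is a regular point.
\end{proof}

\section{Density of regular points and uniqueness} \label{section:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ and $\Sigma$ be as in Theorem~\ref{thm:slices}. The regular set is open in $H$, and we must show that it is dense.

First, $H\cap\Omega$ is dense in $H$. Indeed, let $\beta$ be a ball centered at a point of $M$. The connected set $\beta\cap\Omega$ meets both $P$ and $Q$ and is covered by $\ol P\cup\ol Q$. So it meets $H$.

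Now let $V=\Delta\times T\subset\Omega$ be any bidisc that meets $H$. If some point of $H\cap V$ lies over $\Delta\setminus\Sigma$, then that point is regular.

Otherwise, for each $z\in\Delta\setminus\Sigma$, the disc $\{z\}\times T$ misses $\ol P\cap\ol Q$. It therefore lies in one of the sets $\ol P$, $\ol Q$ and misses the other. Since $\Sigma$ is nowhere dense, the points over $\Delta\setminus\Sigma$ are dense in the open sets $P\cap V$ and $Q\cap V$. It follows that $\ol P\cap V$ and $\ol Q\cap V$ are unions of discs $\{z\}\times T$. Hence $H\cap V=E\times T$ for some $E\subset\Delta$. Every point of $H\cap V$ is then regular, with the roles of $z$ and $w$ interchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thin}]
Let $H=\ol P\cap\ol Q$ be any weak solution, and let $X=\ol\Omega\setminus(P\cup Q)$. Then $H\subset X$ and $X\cap\partial\Omega=M$. The set $X\cap\Omega$ is pseudoconcave, because its complement in $\Omega$ is a disjoint union of two pseudoconvex open sets. By Lemma~\ref{lemma:concave}(a), $X\subset\widehat M$.

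The complement of a polynomial hull has no bounded components. So every component of $\ol\Omega\setminus\widehat M$ meets $A$ or $B$. It lies in $Q$ in the first case and in $P$ in the second. Therefore $P\setminus\widehat M$ and $Q\setminus\widehat M$ are the same for all weak solutions.

If $\widehat M$ has no interior, these two sets are dense in $P$ and $Q$, and so they determine $H$. Given a nonconstant complex linear function, take it as the coordinate $z$. The solution in Theorem~\ref{thm:slices} must be $H$, so the singular points of $H$ in $\Omega$ project into the nowhere dense set $\Sigma$.
\end{proof}

\end{document}
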